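\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\jb}[1]{\langle #1\rangle}
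\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\ext}{ext}

\begin{document}

\title{Weak universality of the hyperbolic $\Phi^4_3$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study weakly nonlinear wave equations with an even polynomial potential on a large three-dimensional torus, at thermal equilibrium. We assume a positivity condition on the averaged potential and tune the mass. We then prove that the rescaled Gibbs measures and flows converge, globally in time, to the hyperbolic $\Phi^4_3$ model. The limit depends on the potential through a single constant. The proof does not use the existing well-posedness theory for the limit, and gives a new construction of it.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nonlinear wave equations on large tori}

Let $V$ be an even polynomial of degree $2m\ge4$. Our subject is the large-scale behavior of the nonlinear wave equation (NLW)
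\begin{equation}\label{micro}
\dt^2v-\Delta v+N^{-1}\Pi\big(V'(\Pi v)+\theta_N\Pi v\big)=0,
\qquad (t,x)\in\R\times(\R/2\pi N\Z)^3 .
\end{equation}
Here $N$ is a large integer and $\theta_N$ is a constant to be tuned. The multiplier $\Pi=\zeta(D)$ smooths at unit scale: $\zeta$ is real, smooth and radial, equal to $1$ for $|\xi|\le\frac12$ and to $0$ for $|\xi|\ge1$.

Put $\zeta_N=\zeta(\cdot/N)$ and $\Pi_N=\zeta_N(D)$. The field $u(t,x)=N^{1/2}v(Nt,Nx)$ lives on $\T^3=(\R/2\pi\Z)^3$ and solves
\begin{equation}\label{macro}
\dt^2u-\Delta u+N^{3/2}\Pi_NV'(N^{-1/2}\Pi_Nu)+N\theta_N\Pi_N^2u=0 .
\end{equation}
Weak universality is the prediction that, as $N\to\infty$, this equation forgets $V$ and $\zeta$ and becomes the renormalized cubic NLW
\begin{equation}\label{limit}
\dt^2u-\Delta u+\tfrac{\fg}6u^3-\infty\cdot u=0,
\end{equation}
known as the hyperbolic $\Phi^4_3$ model. We prove this prediction for Gibbs initial data and for all times.

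\subsection{Gibbs measures and renormalization}

Let $\omega_k=\max(|k|,1)$ for $k\in\Z^3$. Then $\omega^2=-\Delta+\pi_0$, where $\pi_0$ projects onto the constants. We define $H^s$ with the weight $\omega^s$ and take $\cH=H^{-2}\times H^{-3}$ as phase space. Let $\mu$ be the centered Gaussian measure on $\cH$ with covariance $\omega^{-2}\oplus1$. For a symbol $g$, set
\[
C[g](t,x)=\frac1{(2\pi)^3}\sum_{k\in\Z^3}g(k)\frac{\cos(t\omega_k)}{\omega_k^2}e^{ik\cdot x}.
\]
If $\dt^2z+\omega^2z=0$ and the data have law $\mu$, then $\Pi_Nz$ has space-time covariance $C_N=C[\zeta_N^2]$. Its variance is $\sigma_N=\sigma N+O(1)$, where $\sigma=(2\pi)^{-3}\int\zeta^2|\xi|^{-2}d\xi$.

The large scales feel the averaged potential $\bar V(x;s)=\E V(x+\sqrt s\,G)$, with $G$ a standard Gaussian. We assume throughout that
\begin{equation}\label{pos}
\text{the polynomial }\ x^{-4}\Big(\bar V(x;\sigma)-\bar V(0;\sigma)-\tfrac12\partial_x^2\bar V(0;\sigma)x^2\Big)\ \text{ is strictly positive on }\R .
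\end{equation}
The effective coupling is $\fg=\partial_x^4\bar V(0;\sigma)>0$. Define
\[
b_d=N^{2-d/2}\partial_x^d\bar V(0;\sigma_N/N)\quad(d\ge4),\qquad b_d=0\quad(d<4),\qquad P_N(x)=\sum_d\frac{b_d}{d!}x^d .
\]
Wick ordering does not suffice in three dimensions. The further counterterm is
\begin{equation}\label{ST}
\gamma_N=\int_{\T^3}(\cS+\cT)(0,x)\,dx,\qquad
\cS=\sum_p\frac{b_{p+1}^2}{p!}C_N^p,\qquad
\cT=\sum_p\frac{b_pb_{p+2}}{p!}C_N^p,
\end{equation}
which grows like $\log N$. We fix a mass parameter $\fm\in\R$ and choose
\[
\theta_N=-\partial_x^2\bar V(0;\sigma_N/N)+N^{-1}(\gamma_N+\fm).
\]
With Wick ordering relative to $\sigma_N$, equation \eqref{macro} becomes
\begin{equation}\label{NLW}
\dt^2u+\omega^2u+\Pi_N\big(\wick{P_N'(\Pi_Nu)}+(\gamma_N+\fm)\Pi_Nu\big)-\pi_0u=0 .
\end{equation}
Its Gibbs measure is the probability measure $d\rho_N\propto e^{-W(u)}d\mu$, where
\begin{equation}\label{W}
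W(u)=\int_{\T^3}\Big(\wick{P_N(\Pi_Nu)}+\tfrac12(\gamma_N+\fm)\wick{(\Pi_Nu)^2}-\tfrac12\wick{(\pi_0u)^2}\Big)dx .
\end{equation}
This is the image under rescaling of the Gibbs measure of \eqref{micro} at temperature one.

\begin{theorem}\label{THM:meas}
The measures $\rho_N$ converge weakly on $\cH$ to a measure $\rho$ which depends only on $(\fg,\fm)$.
\end{theorem}

For $V(x)=\fg x^4/24$ this is the usual renormalized approximation, so $\rho$ is the $\Phi^4_3$ measure times white noise.

\subsection{Dynamical problem: the hyperbolic $\Phi^4_3$ model as a scaling limit}

Equation \eqref{NLW} splits into a linear equation and a finite-dimensional Hamiltonian system with coercive energy. It therefore has a global flow $\Phi^N_t$ on $\cH$, which preserves $\rho_N$. The following is our main result.

\begin{theorem}\label{THM:main}
There is a measurable map $\Phi:\cH\to C(\R;\cH)$, depending only on $(\fg,\fm)$ up to $\rho$-null sets, with the following properties.
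\begin{itemize}
\item[(i)] Let $X_N$ have law $\rho_N$ and converge in probability to $X$. Then, for every $T>0$,
\[
\sup_{|t|\le T}\|\Phi_t^N(X_N)-\Phi_t(X)\|_{\cH}\longrightarrow0\quad\text{in probability.}
\]
\item[(ii)] Each $\Phi_t$ preserves $\rho$. For all $t,t'\in\R$ we have $\Phi_0=\mathrm{id}$ and $\Phi_{t+t'}=\Phi_t\circ\Phi_{t'}$ almost surely.
\end{itemize}
\end{theorem}

Sequences $X_N$ as in (i) exist by Skorokhod's theorem. Hence the stationary solutions of \eqref{macro} converge in law. Their limit is a deterministic function of its initial value, and it is the same as for the cubic nonlinearity. In this sense $\Phi$ is the flow of \eqref{limit}.

Weak universality was established for the KPZ equation by Hairer and Quastel \cite{HQ}, and for the parabolic $\Phi^4_3$ model in \cite{HX,FG}. For waves, the first results are those of Gubinelli, Koch and Oh \cite{GKO} and of Oh and Thomann \cite{OT}. They are two-dimensional and local in time. Sun, Tzvetkov and Xu \cite{STX} treated Gibbs dynamics for fractional waves in two dimensions, under a condition of the form \eqref{pos}. In three dimensions, Liu, Tzvetkov and Wang \cite{LTW} and Liu \cite{Liu} treated the fractional model, in which stronger dispersion makes the field more regular.

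For the wave operator itself, the invariant dynamics of \eqref{limit} were constructed by Bringmann, Deng, Nahmod and Yue \cite{BDNY}. To our knowledge, their universality had remained open. We use no result of \cite{BDNY}, so the case $m=2$ of Theorem \ref{THM:main} is also a new construction of such dynamics.

\begin{remark}
The cutoff in \cite{BDNY} differs from ours. We prove independence of the cutoff only within the smooth radial class above.
\end{remark}

\begin{remark}
The local statement, Lemma \ref{LEM:local}, also holds with $\mu$ in place of $\rho_N$: take $Y=h=0$ in Subsection \ref{SUB:trees}. This is a three-dimensional analogue of the scaling limit in \cite{OT}. There only the data are smoothed. Here it matters that $\Pi$ appears in the equation, because of \eqref{FDT} below.
\end{remark}

\subsection{Outline of the argument}

The proof has two main ingredients.

The first is a deterministic result, Proposition \ref{PROP:abs}. It solves an equation with infinitely many scales from bounds on Picard trees of bounded order, and needs no ansatz for the solution. In these trees the low frequencies are frozen, at a large polynomial cost per vertex. We remove the cost by taking a geometric mean over many choices of the freezing scale. Freezing frequencies below a small power of the top scale is an idea of Deng, Nahmod and Yue \cite{DNY}. Inverting the linearized equation by a truncated tree expansion is as in Deng and Hani \cite{DH}. See \cite{Kup,Duch} for scale-by-scale constructions in the parabolic setting.

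The second is a bound for trees of every order. The wave kernel in three dimensions is carried by the light cone, and its time integral is the Coulomb potential. Each real-time diagram is therefore dominated by a Euclidean one. High frequencies in a covariance force two vertices to be almost null separated, and this gives a gain. Physical space methods for two-dimensional random waves were developed in \cite{Zine,FZ}.

The cancellations we need come from the formula for the Duhamel kernel
\begin{equation}\label{FDT}
\cK[g]=-\mathbf 1_{t>0}\,\dt C[g].
\end{equation}
They correspond to the sine cancellation and the ``1533'' cancellation found in \cite{BDNY}. Our treatment of the measures adapts the drift and the change of measure of Barashkov and Gubinelli \cite{BG1,BG2}. The passage to long times is a form of Bourgain's invariant measure argument \cite{Bo}.

Exponents written $c,C>0$ depend only on $m$, except for powers of logarithms. The number $\eps>0$ is arbitrarily small and $A$ is arbitrarily large. Implicit constants may depend on these, on $V,\zeta,\fm$ and on the size of a diagram, but never on $N$ or on any other scale. On $\T^3$, $|x|$ is the distance to $0$, and $\hat f(k)=\int fe^{-ik\cdot x}dx$.

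\section{Probabilistic tools}\label{SEC:tools}

\subsection{Covariance kernels and Wick powers}

Fix a smooth nonincreasing function $\chi$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Set $\chi_\ld(k)=\chi(\omega_k/\ld)$, so that $\chi_1=0$. We use the same notation for a symbol and its multiplier. A \emph{cutoff at scale $Q$} is a product of boundedly many factors $\chi_\ld$ and $\zeta_N$ whose smallest index is comparable to $Q$. Write
\[
\fp_Q(x)=(|x|+Q^{-1})^{-1},\qquad \fc_Q(t,x)=\jb{Q(|t|-|x|)}^{-10}.
\]

\begin{lemma}\label{LEM:ker}
Let $g,g'$ be cutoffs at scale $Q$, let $D=C[g]^p-C[g']^p$, and let $|t|\le1$. Then
\begin{equation}\label{ker1}
|C[g]|\les\fp_Q,\qquad|\dt C[g]|\les Q\fp_Q\fc_Q+1,\qquad|D|+Q^{-1}|\dt D|\les\fp_Q^p\fc_Q .
\end{equation}
The last bound, with $p=1$, also holds for $C[\tilde g]$ if $\tilde g$ is a radial bump adapted to $|k|\sim Q$. For $p\le2$,
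\begin{equation}\label{ker2}
\int_0^1\sup_k|\dt\hat D(t,k)|\,dt\les Q^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $Q$ is large. On $\R^3$, the kernel of $g(\xi)\cos(t|\xi|)|\xi|^{-2}$ is
\[
\frac{S(|x|+t)+S(|x|-t)}{8\pi|x|},\qquad S(r)=\frac2\pi\int_0^\infty g(\varrho)\frac{\sin(r\varrho)}\varrho\,d\varrho .
\]
The function $S(\cdot/Q)$ is smooth and odd, and tends rapidly to $\pm1$. For an annular symbol, such as $g-g'$, it is an odd Schwartz function. Poisson summation then shows that, on $[-\pi,\pi]^3$, the periodic kernel differs from the Euclidean one by $O(Q^{-A})$ together with all derivatives. Summing over dyadic annuli, we see that $C[g]$ differs from its Euclidean counterpart by a uniformly smooth function. This gives \eqref{ker1}.

For $p=1$, \eqref{ker2} is immediate. Let $p=2$. Since $\|\dt D(t)\|_{L^1}\les1$, it suffices to treat $t\ge Q^{-1/2}$. Up to a negligible error, $D$ is then a sum of terms $F(Q(|x|-t))G(t,x)$. Here $F$ is Schwartz, $G$ is supported in $|x|\sim t$, and $|\partial^\alpha G|\les t^{-2-|\alpha|}$. With $r=t+s/Q$, such a term has Fourier transform
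\[
Q^{-1}\int F(s)\int_{S^2}r^2G(t,r\vartheta)e^{-irk\cdot\vartheta}\,d\vartheta\,ds .
\]
A time derivative costs $|k|+t^{-1}$, and stationary phase on the sphere gains $\jb{tk}^{-1}$. Hence $|\dt\hat D|\les(Qt)^{-1}$.
\end{proof}

In particular,
\begin{equation}\label{ker3}
\|D(t)\|_{L^1_x}\les Q^{p-3}\jb{Qt}^{-1}\qquad(p\ge3).
\end{equation}

Let $(Z_\ld)_{\ld\ge1}$ be the centered Gaussian process with independent increments such that $Z_\ld$ has covariance $\chi_\ld\omega^{-2}$. We write
\[
\dot C_\ld=\ld\partial_\ld\chi_\ld\,\omega^{-2},\qquad d^*\ld=d\ld/\ld .
\]
Thus $Z_\ld=\int_1^\ld\dot C^{1/2}dB$ for a cylindrical Brownian motion $B$ in the time $\log\ld$. The operator $\dot C_\ld$ is supported on $\ld/2\le\omega\le\ld$ and has norm $O(\ld^{-2})$ on every $L^q$.

Given a large parameter $\Ld$, the letter $\Xi$ denotes any random variable whose moments are all $O(\Ld^\eps)$ for every $\eps>0$. Let $\wick{Z^d}$ be a Wick product of $d\ge1$ translates of $Z_\ld$ or of $\Pi_NZ_\ld$. For $M\les\ld\les\Ld$,
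\begin{equation}\label{wick}
\|\chi_M\wick{Z^d}\|_{L^\infty}\le\Xi\,\ld^{d/2}(M/\ld)^{\min(d,3)/2}.
\end{equation}
Indeed, the $k$-th Fourier coefficient has variance at most a constant times $\omega_k^{-2}$, $\omega_k^{-1}$, $\log\Ld$ or $\ld^{d-3}$, for $d=1$, $2$, $3$ or $d\ge4$ respectively. One concludes by Bernstein's inequality and the equivalence of moments in a fixed Wiener chaos \cite[Theorem I.22]{Simon}. By Doob's inequality, $\Xi$ can be taken independent of $\ld$.

\subsection{Power counting and intersections of cones}

Consider a finite graph whose vertex $v$ has $d_v\le2m$ legs and a position $x_v\in\T^3$. Some legs are paired into lines $e=(e_+,e_-)$ between distinct vertices, and each line has an arbitrary offset $\beta_e\in\T^3$. For $\Ld\les N$, put
\[
\mathcal A(x)=\prod_{d_v>4}N^{2-d_v/2}\prod_e\fp_\Ld(x_{e_+}-x_{e_-}-\beta_e).
\]
For a set $S$ of vertices, let $\ext(S)$ count the legs of $S$ that do not belong to a line inside $S$. Set
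\[
\mathfrak d(S)=\sum_{v\in S}\max\big(1,3-\tfrac{d_v}2\big)+\tfrac12\ext(S)-3 .
\]

\begin{lemma}\label{LEM:pc}
Let $S$ range over the connected sets with $|S|\ge2$.
\begin{itemize}
\item[(i)] If always $\mathfrak d(S)\ge0$, then $\|\mathcal A\|_{L^1}\les\Ld^\eps$.
\item[(ii)] If always $\mathfrak d(S)\ge|S|/3$, then $\|\mathcal A\|_{L^{1+1/(6m)}}\les\Ld^\eps N^{-n/7}$, where $n$ counts the vertices with $d_v\ge6$.
\end{itemize}
\end{lemma}

\begin{proof}
This is the classical sector argument. Let $\eta=0$ in (i) and $\eta=1/(6m)$ in (ii). At a logarithmic cost, fix the dyadic size $r_e^{-1}$ of each factor $\fp_\Ld$. For dyadic $r\in[N^{-1},1)$, consider the components $S$ of the graph formed by the lines with $r_e\le r$.

Integration along a minimal spanning forest bounds the volume of the sector by a constant times $\prod_r\prod_S2^{-3(|S|-1)}$. Let $I(S)\le m|S|$ be the number of lines inside $S$. Each pair $(r,S)$ then contributes to $\int\mathcal A^{1+\eta}$ a factor at most $2^{-q}$, where
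\[
q=3(|S|-1)-(1+\eta)I(S)+\tfrac12\sum_{v\in S}(d_v-4)_+=\mathfrak d(S)-\eta I(S).
\]
In (i) we have $q\ge0$. In (ii) we have $q\ge|S|/6$, except that $q\ge0$ when $S$ is a single vertex with $d_v<6$.
\end{proof}

\begin{lemma}\label{LEM:cone}
For $a\ne a'$ in $\T^3$, $\tau\in\R$ and $0<\delta<1$, the set of $x\in\T^3$ with $\big||x-a|\pm|x-a'|-\tau\big|\le\delta$ has measure $O\big((\delta/|a-a'|)^{1/2}\big)$.
\end{lemma}

\begin{proof}
Lift to a bounded subset of $\R^3$, take $a=0$ and write $x=r\vartheta$. Squaring gives
\[
|a'|^2-\tau^2+2r(\tau-a'\cdot\vartheta)=O(\delta).
\]
The directions with $|\tau-a'\cdot\vartheta|\le\eta|a'|$ have measure $O(\eta)$. For any other direction, $r$ lies in an interval of length $O(\delta/(\eta|a'|))$. Optimize in $\eta$.
\end{proof}

\section{Convergence of the Gibbs measures}\label{SEC:meas}

We treat two models together:
\[
(P,\Pi,\Ld)=(P_N,\Pi_N,2N)\qquad\text{and}\qquad(P,\Pi,\Ld)=(\fg x^4/24,\mathrm{Id},\Ld).
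\]
For $\ld\le\Ld$, define $\gamma(\ld)$ and $W_\ld$ by \eqref{ST} and \eqref{W}, using $P$ and $\Pi$, with all covariances and Wick orderings taken relative to $Z_\ld$.

Let $X$ be the canonical path, $(\mathcal F_\ld)$ its filtration, and $\mathbf P$ the law of $Z$. Set $d\nu\propto e^{-W_\Ld(X_\Ld)}d\mathbf P$. We write $\nu_N$ for this measure in the first model and $\nu^\Ld$ in the second. Under $\nu_N$, the law of $X_\infty$ is the first marginal of $\rho_N$.

\subsection{An a priori bound}

Put $\cW^{(l)}_\ld=\wick{P^{(l)}(\Pi Z_\ld)}$ and define the first order drift
\begin{equation}\label{Y}
Y_\ld=-\int_1^{\min(\ld,\Ld)}\dot C_{\ld'}\Pi\cW^{(1)}_{\ld'}\,d^*\ld' .
\end{equation}

\begin{lemma}\label{LEM:apriori}
Let $\tilde\nu$ be $\nu$ conditioned on an event of probability $\delta>0$ which belongs to some $\mathcal F_\ld$. Under $\tilde\nu$ we can write $X=Z+Y+h$, where $Z$ has law $\mathbf P$, $h_\ld$ has frequencies at most $\ld$, and
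\[
\E\sup_\ld\|h_\ld\|_{H^1}^2\les\Ld^\eps+\log(1/\delta).
\]
\end{lemma}

\begin{proof}
We use F\"ollmer's entropy formula \cite{Lehec}. A measure of finite relative entropy $\Ent$ on Wiener space is the law of a Brownian motion plus an adapted drift $\int v$ with $\frac12\E\|v\|_{L^2}^2=\Ent$. Conversely, for any adapted drift this energy bounds the entropy from above.

Write the drift of $\tilde\nu$ as $y+r$, where $y=-\mathbf 1_{\ld\le\Ld}\dot C^{1/2}\Pi\cW^{(1)}$. Let $h=\int\dot C^{1/2}r\,d^*\ld$. Then $\|h_\ld\|_{H^1}\le\|r\|_{L^2}$. Since $\cW^{(1)}$ is a martingale, $\E\jb{y,r}=-\E\jb{\cW_\Ld^{(1)},\Pi h_\Ld}$. Using $Z+Y$ as a competitor in the Gibbs variational principle, we obtain
\begin{equation}\label{var}
\E\big[\Gamma+\tfrac12\|r\|_{L^2}^2\big]\le\Ent(\tilde\nu|\nu)=\log(1/\delta),
\end{equation}
where, with everything evaluated at $\Ld$,
\[
\Gamma=W(Z+Y+h)-W(Z+Y)-\jb{\cW^{(1)},\Pi h}.
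\]
We claim that $\Gamma\ge-\frac14\|h\|_{H^1}^2-\Xi$ outside an event of probability $O(\Ld^{-A})$. On the exceptional event, $W\ge-\Ld^C$ gives the same bound with $\Ld^C\Xi$ in place of $\Xi$. The lemma then follows from \eqref{var}.

To prove the claim, absorb $\Pi$ into $Y$ and $h$, and set $U=Y+h$. Apart from the mass terms,
\[
\Gamma=\sum_{l\ge2}\frac1{l!}\jb{\cW^{(l)},U^l-Y^l}.
\]
By \eqref{wick}, the norms of $\cW^{(2)}$, $\cW^{(3)}$ and $Y$ in $B^{-1}_{\infty,\infty}$, $B^{-1/2}_{\infty,\infty}$ and $B^{1/2}_{\infty,\infty}$ are at most $\Xi$. Also $\|\cW^{(2)}Y\|_{H^{-1}}\le\Xi$. Indeed, its second moment is a sum of connected graphs with four vertices of even degree at least $4$, to which Lemma \ref{LEM:pc}(i) applies. All frequencies are $O(\Ld)$, so sums over dyadic blocks cost only logarithms. Hence the mass terms and the terms $l=2,3$ are bounded by
\[
\Xi\big(1+\|h\|_{H^1}+\|h\|_{H^1}\|h\|_{L^2}+\|U\|_{L^4}^2(1+\|h\|_{H^{1/2}})\big).
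\]
By interpolation and Young's inequality, this is at most $\eta\|h\|_{H^1}^2+\eta\|U\|_{L^4}^4+\Xi$ for any fixed $\eta>0$. This settles the second model.

In the first model, put $f=N^{-1/2}U$. The terms $U^l$ with $l\ge4$ sum to
\[
\mathcal P+\sum_{4\le l<2m}N^2\int\xi_lf^l,\qquad\mathcal P=\int P_N(U)\gtrsim N^2\int(f^4+f^{2m}),
\]
where we used \eqref{pos}. Here $\xi_l$ is a bounded combination of the fields $N^{-d/2}\wick{Z^d}$ with $d\ge1$.

Split $f=f_<+f_>$ at frequency $N^{3/4}$, and let $\mathcal E=1+\mathcal P+\|h\|_{H^1}^2$. By \eqref{wick}, $N^2|\int\xi_lf_<^l|\le\Xi N^{-1/8}\mathcal P$. With $q=(l+1)/2\in[\frac52,m]$, H\"older's inequality bounds the rest by
\[
\Xi\big(N^2\|f\|_{L^{l+1}}^{l+1}\big)^{1-1/q}\big(N^2\|f_>\|_{L^q}^q\big)^{1/q}.
\]
The contribution of $Y$ to $N^2\|f_>\|_{L^q}^q$ is at most $\Xi N^{2-7q/8}$. That of $h$ is $O(N^{-1/2}\mathcal E)$ when $q$ is replaced by $2$, and at most $\Xi\mathcal E$ when $q$ is replaced by $2m$. By interpolation, all these error terms are at most $\Xi N^{-c}\mathcal E$. They are absorbed outside an event of probability $O(N^{-A})$. The terms $Y^l$ are at most $\Xi$.
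\end{proof}

\subsection{Integrating out the small scales}

By It\^o's formula, for $M\le\Ld$,
\begin{equation}\label{ito}
\begin{split}
e^{-W_\Ld(X_\Ld)}=e^{-W_M(X_M)}&\exp\Big(-\int_M^\Ld\jb{\nabla W_\ld,dX_\ld}-\frac12\int_M^\Ld\jb{\nabla W_\ld,\dot C_\ld\nabla W_\ld}\,d^*\ld\Big)\\
\times&\exp\Big(\frac12\int_M^\Ld\mathcal R_\ld(X_\ld)\,d^*\ld\Big),
\end{split}
\end{equation}
where
\[
\mathcal R_\ld(X)=\jb{\nabla W_\ld,\dot C_\ld\nabla W_\ld}(X)-\ld\gamma'(\ld)\int\wick{(\Pi X)^2}.
\]
The next lemma says that $\mathcal R_\ld$ is almost constant.

\begin{lemma}\label{LEM:grad}
If $2\le\ld\le\Ld$ and $U$ has frequencies at most $\ld$, then
\[
\|\nabla\mathcal R_\ld(Z_\ld+U)\|_{H^{-1}}\le\Xi\,\ld^{-1/6}\big(1+\|U\|_{H^{1/3}}+\|U\|_{L^6}\big)^C,
\]
where $\Xi$ may depend on $\ld$ but not on $U$.
\end{lemma}

\begin{proof}
Let $\mathsf C_\ld$ be the covariance of $\Pi Z_\ld$, and let $\tilde P=P+\frac12(\gamma(\ld)+\fm)x^2$. Wick's theorem gives
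\[
\jb{\nabla W_\ld,\dot C_\ld\nabla W_\ld}=\sum_{p\ge1}\frac1{p!}\iint\ld\partial_\ld(\mathsf C_\ld^p)(x-x')\,\wick{\tilde P^{(p)}(\Pi X(x))\tilde P^{(p)}(\Pi X(x'))}\,dx\,dx'.
\]
The kernel $\ld\partial_\ld\mathsf C_\ld^p$ has mass $O(\ld^{p-3})$ and decays rapidly beyond distance $\ld^{-1}$. Also $|b_d|\les\ld^{2-d/2}$. So the part of degree $d$ in $X$ has a kernel of mass $O(\ld^{1-d/2})$.

By \eqref{ST}, $\ld\gamma'(\ld)$ is the value at $k=0$ of the symbol of the quadratic part produced by $P$. Hence the quadratic part of $\mathcal R_\ld$ has symbol $O(\Ld^\eps\omega_k/\ld)$. Its gradient is $O(\Ld^\eps\ld^{-1}\|X\|_{L^2})$ in $H^{-1}$, which suffices.

For $d\ge4$, the gradient is an average of terms $\ld^{1-d/2}\wick{Z^{d-1-l}}U^l$ with translated factors. We suppress the norms of $U$.
\begin{itemize}
\item If $l=0$, \eqref{wick} gives $\Xi\ld^{-1/2}$ in $H^{-1}$.
\item If $l\ge2$, \eqref{wick} and $\|U\|_{L^\infty}\les\ld^{1/2}\|U\|_{L^6}$ give $\Xi\ld^{-1/2}$ in $L^2$.
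\item If $l=1$, split $U$ at frequency $\ld^{1/2}$. The high part gives $\Xi\ld^{-1/6}$ in $L^2$. For the low part, split $\wick{Z^{d-2}}$ at frequency $4\ld^{1/2}$. Below it, \eqref{wick} gives $\Xi\ld^{-1/2}$. Above it, the product has frequencies at least $\ld^{1/2}$, which gives the same bound in $H^{-1}$.\qedhere
\end{itemize}
\end{proof}

\begin{proposition}\label{PROP:TV}
If $N\ge M^4$, the restrictions of $\nu_N$ and $\nu^M$ to $\mathcal F_M$ are at total variation distance $O(M^{-c})$.
\end{proposition}

\begin{proof}
We show that $\nu$ and $\nu^M$ are at distance $O(\Ld^{-c})$ on $\mathcal F_M$ in two cases: $M=N^{1/4}$ in the first model, and $M\in[\Ld^{1/4},\Ld]$ in the second. The proposition follows by iteration.

Let $\mathbf Q$ agree with $\nu^M$ on $\mathcal F_M$. Afterwards let it follow
\[
dX=dZ-\dot C_\ld\nabla W_\ld(X)\,d^*\ld
\]
up to $\Ld$, with the drift switched off once $\|X_\ld\|_{L^\infty}\ge\ld^{1/2}\Ld^{2\eps}$. Fix $\eps$ small. We claim that under both $\nu$ and $\mathbf Q$, with probability $1-O(\Ld^{-c})$, this threshold is not reached and $X=Z+Y+h$ with $\sup_{M\le\ld\le\Ld}\|h_\ld\|_{H^1}\le\Ld^{C\eps}$.

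For $\nu$ this follows from Lemma \ref{LEM:apriori} and Bernstein's inequality. For $\mathbf Q$, the same lemma applies at $\ld=M$, because the drifts \eqref{Y} of the two models differ there by at most $\Xi M^{3/2}/N$ in $H^1$. Put $U=X-Z$. Before the threshold is reached,
\[
\|\ld\partial_\ld U_\ld\|_{L^\infty}\le\ld^{-1/2}\Ld^{C\eps},\qquad\|\ld\partial_\ld h_\ld\|_{H^1}\le\Ld^{C\eps}(1+\|U_\ld\|_{L^2}).
\]
The second bound is the mean value theorem applied to $\wick{P'}$. The first gives $\|U_\ld-U_M\|_{L^\infty}\le1$. The claim follows.

Next we control the last factor in \eqref{ito}. By Lemma \ref{LEM:grad}, removing $h$ changes $\int_M^\Ld\mathcal R_\ld\,d^*\ld$ by at most $\Xi\Ld^{-c}$. A Cameron--Martin shift of $B$ of unit norm changes $Z_\ld+Y_\ld$, to first order, by at most $\Xi$ in $H^1$, since $\|\cW_\ld^{(2)}\|_{L^\infty}\le\Xi\ld$. Lemma \ref{LEM:grad} and the Gaussian Poincar\'e inequality therefore bound the variance of $\mathcal R_\ld(Z_\ld+Y_\ld)$ by $O(\Ld^{-c})$. Thus the last factor in \eqref{ito} is a constant times $1+O(\Ld^{-c})$, with probability $1-O(\Ld^{-c})$ under both measures.

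Finally, $b_4=\fg+O(N^{-1})$. Below the threshold, the functionals $W_M$ of the two models thus differ by $O(\Ld^{C\eps}M^3/N)$. By Girsanov's theorem, $d\nu/d\mathbf Q$ is a constant times $1+O(\Ld^{-c})$ on an event of probability $1-O(\Ld^{-c})$ under both measures. This gives the total variation bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:meas}]
The modes $\omega_k\le M/2$ of $X_\infty$ are $\mathcal F_M$-measurable. By Proposition \ref{PROP:TV}, every finite-dimensional marginal of $\rho_N$ converges to a limit determined by $(\fg,\fm)$.

For tightness, let $L$ be dyadic. Apply Lemma \ref{LEM:apriori} to $\nu^{2L}$ if $N\ge(2L)^4$, and to $\nu_N$ otherwise. This gives $\rho_N(\|\chi_Lu\|_{L^2}>L)\les L^{-c}$ uniformly in $N$, which suffices in $H^{-2}$.
\end{proof}

\section{Uniform local well-posedness}\label{SEC:LWP}

\subsection{A multiscale existence theorem}

Set $N_k=2^{2^k}$. Let $\cX$ be a complex Banach space with closed subspaces $E_0\subset E_1\subset\cdots$. For each $K$, let $F^K(s,w)$ be a continuous $E_K$-valued polynomial in $s=(s_0,\dots,s_K)$ and $w\in\cX$. Assume that
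\[
F^K(0,\cdot)=0,\qquad F^K|_{s_K=0}=F^{K-1}.
\]
We always take $|s_k|\le N_k$. For $j<K$, the equation
\begin{equation}\label{trees}
T=(F^K-F^j)(s,\varphi+T)
\end{equation}
has a unique formal solution $T=\sum_{a\ne0}s_{j+1}^{a_{j+1}}\cdots s_K^{a_K}T_a(\varphi)$. Its coefficients also depend on $s_0,\dots,s_j$.

\begin{proposition}\label{PROP:abs}
Given $\kappa\in(0,1)$ and $C_0\ge1$, there are integers $J,n_0,K_*$ and a number $\kappa'>0$ with the following property. Let $K_0\ge K_*$ and assume:
\begin{itemize}
\item[(a)] For $\|w\|\le3$, we have $\|F^K\|\le\frac14$ if $K<K_0$, and $\|F^K\|\le N_K^{C_0}$ if $K\ge K_0$.
\item[(b)] For $K\ge K_0$, $K-J\le j<K$, $1\le|a|\le n_0$, and $\varphi\in E_j$ with $\|\varphi\|\le2$,
\begin{equation}\label{hyp}
\|T_a(\varphi)\|+N_K^{-C_0}\|DT_a(\varphi)\|_{\cX\to\cX}\le N_j^{C_0|a|}\prod_kN_k^{-\kappa a_k}.
\end{equation}
\end{itemize}
Then there are solutions of $w_K=F^K(1,\dots,1,w_K)$ with $\|w_K\|\le1$, and $\|w_K-w_{K-1}\|\le N_K^{-\kappa'}$ for $K\ge K_0$.
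\end{proposition}

\begin{proof}
Put $C_1=4(C_0+2)$, $C_2=C_0+C_1+1$ and $\eta=\kappa/12$. Take $J\ge C_2/\eta$ and define
\[
e(i)=\kappa-2\eta(1+1/J)^{\min(i,J)}\quad(i\ge0),\qquad e(i)=\kappa-C_22^i\quad(i<0).
\]
For $i\ge0$, this sequence is nonincreasing and at least $\kappa/2$. Summing geometric series gives
\begin{equation}\label{avg}
\frac1J\sum_{l=1}^Je(i-l)\ge e(i)+\eta\qquad(0\le i<J).
\end{equation}

We prove by induction that $w=h+F^K(s,w)$ has a holomorphic solution $U_K(s,h)$ with $\|U_K\|\le1$ on the domain
\[
|s_k|<N_k^{e(K-k)},\qquad\|h\|<N_K^{-C_1}.
\]
For $K<K_0$, the contraction principle gives such a solution with $\|U_K\|\le\frac12$.

Let $K\ge K_0$. Write $s=(s',s'')$, where $s''$ consists of the last $J$ variables. Near $s=0$, let $w(s)$ be the solution with $h=0$, and let $\mathcal G(s)=(1-DF^K(s,w(s)))^{-1}$. Denote their Taylor coefficients in $s''$ by $w_a(s')$ and $\mathcal G_a(s')$.

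\smallskip\noindent
\emph{Step 1: one freezing scale.} Fix $K-J\le j<K$ and let $|s_k|<N_k^{e(j-k)}$ for all $k\le K$. For $k>j$ this radius equals $N_k^\kappa N_j^{-C_2}$. Let $\tilde T$ be the series $T$ truncated at order $n_0$, and put
\[
\varphi(h)=U_j(s,h)-h\in E_j .
\]
By \eqref{hyp}, the map $h\mapsto\tilde T(\varphi(h))$ sends the ball of radius $r=N_j^{-C_1}$ into the ball of radius $r/4$. By Cauchy's estimate it is a $\frac12$-contraction on the ball of radius $r/2$. Let $h(s)$ be its fixed point. With the full series $T$, this construction would give $w(s)$ near $s=0$. So $U_j(s,h(s))$ agrees with $w(s)$ to order $n_0$ in $(s_k)_{k>j}$.

Adding a small source $\psi$ to the equation changes the fixed point problem to $h=\psi+T(\varphi(h)+\psi)$. Differentiating in $\psi$, we see that $\mathcal G(s)$ agrees to the same order with
\[
D_hU_j\,(1-D\tilde T\,D\varphi)^{-1}(1+D\tilde T).
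\]
This operator has norm at most $8N_j^{C_1}N_K^{C_0}$. Hence, for $|a|\le n_0$, the coefficients extend to the polydisc $|s_k|<N_k^{e(J)}$, $k\le K-J$, where they satisfy
\[
\|w_a\|\le\prod_kN_k^{-e(j-k)a_k},\qquad\|\mathcal G_a\|\le8N_j^{C_1}N_K^{C_0}\prod_kN_k^{-e(j-k)a_k}.
\]

\smallskip\noindent
\emph{Step 2: averaging.} The coefficients do not depend on $j$. Take the geometric mean of the $J$ bounds. By \eqref{avg} and $\prod_jN_j\le N_K$,
\[
\|w_a\|\le\prod_kN_k^{-(e(K-k)+\eta)a_k},\qquad\|\mathcal G_a\|\le8N_K^{C_0+1}\prod_kN_k^{-(e(K-k)+\eta)a_k}.
\]

\smallskip\noindent
\emph{Step 3: correction.} Let $\tilde w$ and $\tilde{\mathcal G}$ be the Taylor polynomials of order $n_0$ in $s''$. Put $\varrho=N_{K-J}^{\eta/2}$ and $B=N_K^{C_0+2}$. Enlarge the desired polydisc by the factor $\varrho$ in the variables $s''$. On the larger polydisc,
\[
\|\tilde w-U_{K-J}(s',0)\|\le2J/\varrho,\qquad\|\tilde{\mathcal G}\|\le B/2 .
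\]
Let $\mathcal L=1-DF^K(s,\tilde w)$. The three errors
\[
\tilde w-F^K(s,\tilde w),\qquad\mathcal L\tilde{\mathcal G}-1,\qquad\tilde{\mathcal G}\mathcal L-1
\]
are bounded there by $B^2$ and vanish to order $n_0$ at $s''=0$. By the Schwarz lemma they are at most $B^2\varrho^{-n_0}$ on the desired polydisc. Since $\varrho$ is a fixed power of $N_K$, we can choose $n_0$ so that this is at most $B^{-4}=N_K^{-C_1}$.

Thus $\|\mathcal L^{-1}\|\le B$. Also $\|D^2F^K\|\le B$ near $\tilde w$. The map $w\mapsto w-\mathcal L^{-1}(w-h-F^K(s,w))$ is therefore a contraction on the ball of radius $4B^{-3}$ about $\tilde w$. Its fixed point $U_K$ is holomorphic and satisfies
\begin{equation}\label{close}
\|U_K(s,h)-U_{K-J}(s',0)\|\le3JN_{K-J}^{-\eta/2}.
\end{equation}
For $K_*$ large these errors sum to less than $\frac12$, which closes the induction.

Set $w_K=U_K(1,\dots,1,0)$. We have $U_K(s,0)|_{s_K=0}=U_{K-1}(s,0)$ by analytic continuation. Applying \eqref{close} with $s_K=1$ and with $s_K=0$ bounds $w_K-w_{K-1}$.
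\end{proof}

\subsection{Decomposition of the nonlinearity}\label{SUB:dec}

Let $z$ be the linear solution with the given data, and write $u=z+w$. For $\tau\le1$, we work in the space $\cX_\tau$ of functions with Lipschitz Fourier coefficients and norm
\[
\|w\|=\sup_{k\in\Z^3}\big\||\hat w(t,k)|+\omega_k^{-1}|\dt\hat w(t,k)|\big\|_{L^\infty(0,\tau)} .
\]
This norm controls $(w,\dt w)$ in $\cH$. Let $E_K$ consist of the functions with frequencies at most $N_K$. Time convolutions run over $[0,t]$.

Set $\Sigma=-\mathbf 1_{t>0}\dt\cS$ and $Ru=\Sigma*u-\hat\cS(0,0)u$. Integration by parts gives
\begin{equation}\label{R}
\widehat{Ru}(t,k)=\big(\hat\cS(0,k)-\hat\cS(0,0)\big)\hat u(t,k)-\hat\cS(t,k)\hat u(0,k)-\int_0^t\hat\cS(t-t',k)\,\dt\hat u(t',k)\,dt'.
\end{equation}

Put $\Pi^\alpha=\chi_\alpha\Pi_N$. For dyadic $L\ge2$, let $\Delta_L$ denote the value at $\alpha=L$ minus the value at $\alpha=L/2$. We use four kinds of forces, which we call \emph{wave vertices}:
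\begin{itemize}
\item \emph{quartic}, of scale $L$: $\ \frac{b_4}6\Delta_L\big[\Pi^\alpha\wick{(\Pi^\alpha u)^3}\big]$;
\item \emph{higher}, of degree $d\ge6$ and scale $N$: $\ \frac{b_d}{(d-1)!}\Pi_N\wick{(\Pi_Nu)^{d-1}}$;
\item \emph{mass}, of scale $L$: $\ \fm_N(t)\Delta_L[(\Pi^\alpha)^2]u$, with $\fm_N$ defined in \eqref{mN};
\item \emph{memory}, of scale $L$: $\ -\Delta_L[(\Pi^\alpha)^2]Ru$.
\end{itemize}
Each Wick ordering uses the variance of its argument under $\mu$. The degree of a vertex counts its inputs and its output. Nonzero vertices have scale $O(N)$. The \emph{level} of a vertex is the least $k$ for which its scale is at most $N_k$.

In a Picard tree, the output of a child enters an input of its parent through the kernel $-\cK[1]$. Inputs carrying the Gaussian linear wave may be contracted in pairs. We call the following subdiagrams \emph{divergent}.
\begin{itemize}
\item[(D1)] A parent and a child, both of degree at least $4$, with all but two of their legs joined to each other.
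\item[(D2)] A quartic vertex with two inputs closed into a loop in one of two ways. Either one of these inputs carries a memory vertex whose input is contracted with the other. Or they carry two children of degree at least $4$, all of whose inputs are contracted with each other.
\end{itemize}
Each has one free input and so defines a linear force. Give every vertex of level $k$ the weight $s_k$, and let $\mathcal D(s)$ be the weighted sum of these forces, with their multiplicities in the Picard expansion. Define
\[
\cN(s,u)=\sum_{\text{vertices}}s_{\text{level}}\cdot\text{vertex}(u)-s_0\pi_0u-\mathcal D(s)u .
\]
Let $\cN^K$ be obtained by setting $s_k=0$ for $k>K$, and put
\[
F^K(s,w)=-\cK[1]*\cN^K(s,z+w).
\]
This map involves only the modes $|k|\le N_K$ of the data.

When all $s_k=1$, the sums over scales telescope. By \eqref{FDT}, $\cK[g]\,C[g]^{p-1}=-p^{-1}\dt(C[g]^p)$ for $t>0$. Hence
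\[
\mathcal D(1)u=\Pi_N^2\Big(-\Sigma*u-\big(\hat\cT(0,0)-\hat\cT(t,0)\big)u+\tfrac12b_4\delta_N(t)u\Big).
\]
The first two terms are (D1), with the free input at the child and at the parent respectively. The third is (D2). In it, with $z$ Gaussian,
\[
\delta_N(t)=\E\big(\cK[\zeta_N^2]*\wick{P_N'(\Pi_Nz)}\big)^2+2\,\E\big(\Pi_Nz\cdot\cK[\zeta_N^3]*Rz\big).
\]
We therefore choose
\begin{equation}\label{mN}
\fm_N(t)=\fm+\hat\cT(t,0)+\tfrac12b_4\delta_N(t).
\end{equation}
Then $\cN(1,u)$ is exactly the force in \eqref{NLW}, and $\cN^K=\cN$ once $N_K\ge4N$.

\begin{lemma}\label{LEM:force}
The functions $\fm_N$ are uniformly bounded on $[0,1]$. Suppose that the modes $|k|\le N_K$ of $u$ have norm at most $r$ in $\cX_t$. Then the Fourier coefficients of $\cN^K(s,u)(t)$, and their Lipschitz constants in $u$, are $O\big(\log(2/t)N_K^C(1+r)^{2m}\big)$. For fixed $K$ and $N\to\infty$, they converge in $L^1_t$, uniformly on bounded sets. The limit $\cN^K_\infty$ depends only on $(\fg,\fm)$.
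\end{lemma}

\begin{proof}
Write each $C_N^p$ as a telescoping sum over the dyadic cutoffs $\chi_Q\zeta_N^2$. For fixed $Q$, the resulting piece of $\cS$ has frequencies $O(Q)$ and converges to that of the quartic model. By \eqref{ker3} its $L^1_x$ norm is $O(\jb{Qt}^{-1})$. At $t=0$ it is concentrated on $|x|\les Q^{-1}$. Thus
\[
|\hat\cS(t,k)|\les\log\frac2t,\qquad\int_0^1|\hat\cS(t,k)|\,dt\les\omega_k^{-1/2},\qquad|\hat\cS(0,k)-\hat\cS(0,0)|\les\log(2\omega_k).
\]
The coefficients in \eqref{R} converge to universal limits by dominated convergence. Likewise, $\hat\cT(t,0)$ is bounded and tends to $0$ for $t>0$.

It remains to consider $\delta_N$. Let $\mathsf c(t)=\cos(t\omega_k)/\omega_k^2$ and $\mathsf k=-\mathsf c'$. Up to the factor $(2\pi)^{-3}\zeta_N(k)^4$, the frequency $k$ contributes
\[
\int_0^t\!\!\int_0^t\mathsf k(t-t')\mathsf k(t-t'')\hat\cS(t'-t'',k)\,dt'dt''
\]
to the first term of $\delta_N$. The last term of \eqref{R} contributes exactly the negative of this to the second. What remains is
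\[
\big(\hat\cS(0,k)-\hat\cS(0,0)\big)\big(\mathsf c(0)^2-\mathsf c(t)^2\big)-2\mathsf c(t)\int_0^t\mathsf k(t-t')\hat\cS(t',k)\,dt'=O(\omega_k^{-7/2}).
\]
This is summable, so $\delta_N$ is bounded and has a universal limit.

The assertions on $\cN^K$ follow from these facts and \eqref{R}. Note that $b_4\to\fg$, and that $\cN^K$ contains no higher vertex once $N>N_K$.
\end{proof}

\subsection{Stochastic estimate on the Picard trees}\label{SUB:trees}

Let $\Omega_K\subset\cH$ be the set of data with the following two properties. The modes $|k|\le N_K$ have norm at most $N_K$ in $\cH$. The bound \eqref{hyp} holds in $\cX_1$ for this $K$ and all the $j$, $a$, $\varphi$ and $s$ in Proposition \ref{PROP:abs}(b).

\begin{proposition}\label{PROP:trees}
There are $\kappa$ and $C_0$, depending only on $m$, such that for all $J$, $n_0$ and $A$ we have $\rho_N(\Omega_K^c)\les N_K^{-A}$, uniformly in $N$.
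\end{proposition}

\begin{proof}
\emph{Step 1: reduction to Gaussian variables.} Let $M$ be a large power of $N_K$. By Proposition \ref{PROP:TV}, we may replace $\nu_N$ by $\nu^M$ if $N\ge M^4$. So we work with a measure $\nu$ whose parameter $\Ld$ is at most a fixed power of $N_K$.

Consider data $(Z_\infty+Y_\infty+h,\xi)$, where $\xi$ is an independent white noise. It suffices to find $\eps_0>0$ such that
\begin{equation}\label{allh}
\text{with probability }1-O(N_K^{-2A}),\text{ these data lie in }\Omega_K\text{ for all }h\text{ with }\|h\|_{H^1}\le N_K^{\eps_0}.
\end{equation}
Indeed, let $\mathcal B$ be the set of paths for which $\Omega_K$ fails with $\xi$-probability greater than $N_K^{-A}$. If $\nu(\mathcal B)\ge N_K^{-A}$, then Lemma \ref{LEM:apriori} for $\nu(\cdot\,|\mathcal B)$ contradicts \eqref{allh} when $K$ is large.

\smallskip\noindent
\emph{Step 2: reduction to diagrams.} Expand $T_a(\varphi)$ and $DT_a(\varphi)\psi$ into trees. An input not occupied by a wave child carries one of four things:
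\begin{itemize}
\item the Gaussian wave with data $(Z_\infty,\xi)$;
\item the linear wave with data $(h,0)$;
\item the function $\varphi$ or $\psi$;
\item the wave $\cos(t\omega)Y_\infty$.
\end{itemize}
In the last case, \eqref{Y} supplies a child which we call a \emph{drift vertex}. It sits at time $0$, has degree at least $4$, and has only Gaussian inputs. We fix its scale $\ld\les\min(N,N_K)$ at a logarithmic cost.

Being Lipschitz in time, $\varphi$ has an expansion $\sum c_{l,k}e^{i(lt+k\cdot x)}$ with $\sum\jb l^{1/4}|c_{l,k}|\les N_j^4$. The same holds for the relevant modes of $\psi$, with $N_K$ in place of $N_j$. We thus replace each occurrence of $\varphi$ and $\psi$ by an exponential. We also fix a time and a Fourier mode of the output $T_a$ or $\omega^{-1}\dt T_a$.

The result is a polynomial in $h$. Each homogeneous part is bounded by a power of $\|h\|_{H^1}$ times the Hilbert--Schmidt norm $\mathsf H$ of its symmetric multilinear form on $H^1\times L^2$. We shall prove
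\begin{equation}\label{second}
\E\,\mathsf H^2\les N_K^\eps N_j^{C|a|}\prod_kN_k^{-ca_k},
\end{equation}
with an extra factor $N_K^C$ if $\psi$ is present.

This implies \eqref{allh} with $\kappa=c/4$. Indeed, after taking square roots, a factor $\prod_kN_k^{-\kappa a_k}\le N_K^{-\kappa2^{-J}}$ is to spare. It absorbs the constants and the powers of $N_K^\eps$ and $N_K^{\eps_0}$. Equivalence of moments then allows a union bound over the exponentials, the output modes and a polynomial grid of times. The sum over $l$ converges thanks to the weights $\jb l^{1/4}$. Between grid times, we use the fact that the force is polynomially bounded in $L^2_t$, by Lemma \ref{LEM:force}.

By Wick's theorem, $\E\,\mathsf H^2$ is a sum of diagrams made of two trees with contracted inputs. No vertex is contracted with itself. The $h$-inputs are contracted only across the two trees. Their kernel is again $C[1]$, since $H^1\times L^2$ is the Cameron--Martin space of $\mu$.

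Distinct divergent subdiagrams have no common vertex. Suppose that a diagram has $n\ge1$ of them with all vertices of level greater than $j$. Each occurs once as itself and once, with the opposite sign, through $-\mathcal D(s)$. The diagram thus has total weight $(1-1)^n=0$. So no such subdiagram remains.

\smallskip\noindent
\emph{Step 3: the remaining counterterms.} The terms of $\mathcal D(s)$ that contain both a vertex of level at most $j$ and one of level greater than $j$ have no partner. Let $L_*$ be the largest scale in such a term. We use the fact that $\chi_\alpha\chi_{\alpha'}=\chi_{\alpha'}$ for $\alpha\ge2\alpha'$.
\begin{itemize}
\item Type (D1) with two quartic vertices vanishes unless their scales are comparable. Hence $L_*\les N_j$.
\item Otherwise type (D1) has a sextic parent and a quartic child of scale at most $N_j$. It equals $\Pi_N^2$ times a function of time of size $O(N_j^C/N)$.
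\item In type (D2), the momentum around the loop is $O(N_j)$. Let $L'$ be the largest scale of a child. If $L'\gg N_j$, only loops with two children of comparable scales survive, and \eqref{ker3} applies to the lines between them. So the loop is always $O(N_j^CL'^{-1/2})$. It is independent of the cutoff $\alpha$ of the parent when $\alpha\gg N_j$.
\end{itemize}
If the parent in (D2) has scale $L\gg N_j$, we thus obtain a mass vertex of scale $L$ with coefficient $O(N_j^CL'^{-1/2})$. In all other cases we obtain a linear force on frequencies $O(L_*)$. It is given by a bounded function of time and a convolution kernel of mass $O(N_j^CL_*^{-1/2})$. We call this a \emph{small vertex} of scale $L_*$ and treat it like a memory vertex. From now on we omit the factors $N_j^C$.

\smallskip\noindent
\emph{Step 4: bundles.} By \eqref{ker1}, $\int|\Sigma(y)|\min(1,N_K^A|y|)\,dy\les\log N_K$ uniformly in $N$. Moreover $\hat\cS(0,0)=\int_{0<t<1}\Sigma+O(1)$. So the line leaving a memory vertex of scale $L$ is
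\[
\int\Sigma(y)\big(\cK_L(\cdot-y)-\cK_L\big)\,dy+O(1)\cK_L,
\]
where $\cK_L$ is the Duhamel kernel at frequency $L$. For $A$ large, the part $|y|\le N_K^{-A}$ is negligible by the bound in Step 5, and we discard it. The line is then a superposition of translates of $\cK_L$ of total mass $O(\log N_K)$. We may also insert $\chi_{2L}$ at the input of the vertex.

We give each tree a \emph{root}: a vertex of degree $1$ with fixed time, whose position is integrated to take the Fourier coefficient at $k$. The line to the root is projected on that frequency. It is therefore $O(N_K^\eps\omega_k^{-1})$, and we give it the scale $\omega_k$.

Root lines and the lines leaving memory vertices count as separate \emph{tree bundles} with $p=1$. All other lines are grouped into bundles by their endpoints. A bundle of $p$ lines is of one of three kinds.
\begin{itemize}
\item A \emph{tree bundle} joins a wave vertex to its parent. All its lines have the same cutoff $g$. By \eqref{FDT} it equals $-p^{-1}\mathbf 1_{t>0}\dt(C[g]^p)$.
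\item A \emph{drift bundle} joins a drift vertex to its parent. It has scale $Q=\ld$ and is $O(\fp_Q^p\fc_Q)$.
\item A \emph{covariance bundle} equals $C[g]^p$.
\end{itemize}
In the first and third kinds we telescope over the cutoffs $g\chi_Q$ and fix a dyadic scale $Q$, at a logarithmic cost. Lemma \ref{LEM:ker} then applies.

Let $\mathsf G$ be the product of the scales of all higher wave vertices and small vertices. We claim that the value $\mathsf I$ of each diagram satisfies
\begin{equation}\label{diagram}
|\mathsf I|\les N_K^\eps\,\mathsf G^{-c}\prod_{\text{bundles}}Q^{-c}.
\end{equation}

Let us deduce \eqref{second}. The difference $\Delta_L$ at a quartic or mass vertex vanishes unless an adjacent bundle or exponential has frequency $\gtrsim L$. An exponential from $\varphi$ can play this role only if $L\les N_j$. One from $\psi$ occurs at just one vertex of each tree. So \eqref{diagram} gives a factor $L^{-c}$ for every vertex of scale $L$, up to the permitted losses. A vertex of level $k\ge1$ has $L>N_k^{1/2}$, and \eqref{second} follows.

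We prove \eqref{diagram} by interpolating between two bounds.

\smallskip\noindent
\emph{Step 5: the Fourier bound.} Expand the covariance bundles in spatial Fourier series, whose coefficients have $\ell^1$ norm $O(Q^p)$. All other momenta are then determined. Take the supremum over the momentum in each tree or drift bundle, and integrate the times starting from the leaves. By \eqref{ker2},
\begin{equation}\label{fourier}
|\mathsf I|\les N_K^\eps\prod_{\text{tree bundles, }p\le2}Q^{-1/2}\prod_{\text{other bundles}}Q^C .
\end{equation}

\smallskip\noindent
\emph{Step 6: the physical space bound.} Call a covariance bundle \emph{exceptional} if it closes a loop of one of the two shapes in (D2). By Step 2, such a loop hangs from a higher vertex or passes through a small vertex. Call a bundle \emph{constrained} if it is a drift bundle, or a non-exceptional covariance bundle between two wave vertices. We show that
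\begin{equation}\label{phys}
|\mathsf I|\les N_K^\eps\,\mathsf G^{-c}\prod_{\text{constrained bundles}}Q^{-c}.
\end{equation}

Take absolute values and use \eqref{ker1}. For a constrained bundle we use
\[
\fc_Q\les\mathbf 1\big\{\big||t|-|x|\big|\le\delta\big\}+Q^{-1},\qquad\delta=Q^{-1/2},
\]
and let $\mathcal C$ be the product of these majorants. For other covariance bundles we use $\fc_Q\le1$.

Each tree bundle is dominated by a superposition of measures
\[
\fp_Q(x-\beta)^p\,\delta_0(t-\beta_0-|x-\beta|)\,dx,
\]
whose total mass in the parameters $(\beta_0,\beta)$ is $O(N_K^\eps)$. Here $\delta_0$ is the Dirac mass. We fix these parameters. The time of each wave vertex is then a function of its own position and the positions of its ancestors.

Call two vertices of degree at least $4$ a \emph{marginal pair} if all but two of their legs are joined to each other. Such pairs are disjoint. Since (D1) has been removed, there are only two kinds:
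\begin{itemize}
\item[($\alpha$)] two childless vertices, all of whose inputs are contracted with each other;
\item[($\beta$)] a wave vertex and a drift child.
\end{itemize}
Fix the relative position of each marginal pair, and merge the pair into one vertex of degree $2$. The relative position has weight $N^{3-p}\fp_Q^p$, including the two vertex coefficients. Its mass is $O(N_K^\eps)$ if $p=3$, and $O(Q/N)$ if $p\ge4$.

What remains is an integral $\int\mathcal A\,\mathcal C$ over independent uniform positions, with $\mathcal A$ as in Lemma \ref{LEM:pc}. We check hypothesis (ii) of that lemma.
\begin{itemize}
\item If $S$ contains no root, some output leaves it, and $\ext(S)\ge2$ by parity. Hence $\mathfrak d(S)\ge|S|-2$. When $|S|=2$ we have $\mathfrak d(S)\ge1$, because $S$ is not marginal.
\item If $S$ contains a root, then $\mathfrak d(S)\ge|S|-\frac32+\frac12\ext(S)$, and $\ext(S)\ge1$ when $|S|=2$.
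\end{itemize}
By H\"older's inequality, it now suffices to bound the probability that a given family of the constraints $||t|-|x||\le\delta$ holds.

Reveal the positions one by one, parents before children and pairs of type ($\alpha$) last.

The constraint of a drift bundle confines the drift vertex to a spherical shell of thickness $O(\delta)$ determined by earlier positions. For a pair of type ($\beta$), it instead fixes the time of the parent up to $O(\delta)$, which confines the parent to such a shell. In both cases the conditional probability is $O(\delta)$.

The constraint of a covariance bundle is a union of conditions
\[
\big||x-a|\pm|x-a'|-\tau\big|\le\delta
\]
on the later position $x$, where $a,a',\tau$ are determined by earlier positions. Up to fixed offsets, $a$ and $a'$ are as follows.
\begin{itemize}
\item For a pair of type ($\alpha$), they are the positions of the two parents.
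\item Otherwise, they are the positions of the parent of the later vertex and of the earlier vertex.
\end{itemize}
In both cases these are two different variables. This is because contractions with the parent belong to the tree bundle, and exceptional bundles have been excluded. The event $|a-a'|\le\delta^{1/2}$ has conditional probability $O(\delta^{3/2})$ when the later of the two is revealed. Outside this event, the constraint has conditional probability $O(\delta^{1/4})$ when $x$ is revealed, by Lemma \ref{LEM:cone}.

Each constraint is thus covered by at most two events, each of conditional probability $O(Q^{-1/8})$ at one position. That position is an endpoint of the bundle or the parent of an endpoint. So the number of events assigned to any position is bounded in terms of $m$. Keeping the event of largest scale at each position, we bound the probability by $\prod Q^{-c}$. The exponent $c$ does not depend on the size of the diagram.

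It remains to collect $\mathsf G^{-c}$. Small vertices carry their own factor. Higher vertices outside marginal pairs gain $N^{-1/7}$ from Lemma \ref{LEM:pc}(ii). A marginal pair with a higher vertex has $p\ge4$ and so carries $Q/N$. A constraint at that pair supplies $Q^{-c}$, and together these give $N^{-c}$. The only pairs without a constraint are exceptional. They hang from a higher vertex which is in no marginal pair, and they share its gain. This proves \eqref{phys}.

\smallskip\noindent
\emph{Step 7: interpolation.} Consider a bundle that loses in \eqref{fourier} and is not constrained. There are three cases.
\begin{itemize}
\item A covariance bundle at a drift vertex has scale at most a constant times that of the drift bundle.
\item A tree bundle with $p\ge3$ touches a higher vertex, since (D1) has been removed. Its scale is $O(N)$.
\item An exceptional bundle has scale at most a constant times that of its higher or small vertex.
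\end{itemize}
Degrees are at most $2m$. After decreasing $c$, we may therefore extend the product in \eqref{phys} to all bundles that lose in \eqref{fourier}. A geometric mean of the two bounds, with a small weight on \eqref{fourier}, gives \eqref{diagram}.
\end{proof}

\section{Weak universality: proof of Theorem \ref{THM:main}}

We first approximate the flows for a short time by a Lipschitz map that does not depend on $N$. Let $\|\cdot\|_\tau$ be the norm of $C([0,\tau];\cH)$.

\begin{lemma}\label{LEM:local}
For all small $\tau>0$ and all $\eta>0$ there is a Lipschitz map $\Psi:\cH\to C([0,\tau];\cH)$, with $\Psi(X)(0)=X$, such that
\[
\limsup_{N\to\infty}\rho_N\big(\|\Phi^N-\Psi\|_\tau>\eta\big)\les\tau^2,
\]
uniformly in $\eta$. For two choices of $(V,\zeta)$ with the same $(\fg,\fm)$, one map $\Psi$ serves both.
\end{lemma}

\begin{proof}
Take $\kappa$ and $C_0$ from Proposition \ref{PROP:trees}. By Lemma \ref{LEM:force}, we may enlarge $C_0$ so that on $\Omega_K$, for $K$ large and $\|w\|\le3$,
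\[
\|F^K(s,w)\|_{\cX_\tau}\le\tau^{1/2}N_K^{C_0}.
\]
Take $J$ and $n_0$ from Proposition \ref{PROP:abs}. Let $K_0$ be the largest integer with $\tau^{1/2}N_{K_0}^{C_0}\le\frac14$. Then $N_{K_0}$ is at least a fixed power of $1/\tau$. By Proposition \ref{PROP:trees}, the event $\bigcap_{K\ge K_0}\Omega_K$ has $\rho_N$-probability $1-O(\tau^2)$.

On this event Proposition \ref{PROP:abs} applies in $\cX_\tau$. Indeed, \eqref{hyp} passes from $\cX_1$ to $\cX_\tau$ by causality, since inputs can be extended constantly in time. For $N_K\ge4N$, uniqueness for \eqref{NLW} shows that $z+w_K$ is its solution $u$. Hence
\[
\|u-z-w_K\|_{\cX_\tau}\les N_K^{-\kappa'}\qquad(K\ge K_0),
\]
uniformly in $N$. Fix $K$ so that the corresponding error in $\|\cdot\|_\tau$ is at most $\eta/2$.

The equation $w=-\cK[1]*\cN^K_\infty(1,z+w)$ is a finite-dimensional Volterra system. Multiply its force at time $t$ by a Lipschitz cutoff of the $\cX_t$ norm of the modes $|k|\le N_K$ of $z+w$. The modified system is globally Lipschitz, and we let $\Psi$ map the data to $(z+w,\dt(z+w))$.

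On the event above, $\|w_K\|\le1$ and the relevant modes of $z$ are bounded in terms of $K$. So the cutoff can be chosen inactive along $z+w_K$. By Lemma \ref{LEM:force} and Gronwall's inequality, $\|w_K-w\|_{\cX_\tau}\to0$ as $N\to\infty$, uniformly on the event. The last assertion holds because $\cN^K_\infty$ depends only on $(\fg,\fm)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:main}]
Fix $T,\eta>0$ and let $\tau=T/n$. Choose maps $\Psi_n,\Psi_{n-1},\dots,\Psi_1$ from Lemma \ref{LEM:local}, in this order. Take the accuracy of $\Psi_i$ so small that it stays below $\eta/n$ after multiplication by the Lipschitz constants of $\Psi_{i+1},\dots,\Psi_n$. Applying these maps successively defines a Lipschitz map $\Psi^\eta:\cH\to C([0,T];\cH)$.

The state at each time $i\tau$ has law $\rho_N$. So the probability that some step misses its accuracy is asymptotically $O(n\tau^2)=O(T\tau)$. For $n$ large we obtain
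\begin{equation}\label{global}
\limsup_{N\to\infty}\rho_N\big(\|\Phi^N-\Psi^\eta\|_T>\eta\big)\le\eta .
\end{equation}

The set where $\|\Psi^\eta-\Psi^{\eta'}\|_T>\eta+\eta'$ is open. By \eqref{global} and Theorem \ref{THM:meas}, it has $\rho$-measure at most $\eta+\eta'$. Hence $\Psi^\eta$ converges in $\rho$-probability to a measurable map $\Phi$ as $\eta\to0$. The same argument shows that the limit does not depend on the choice of maps satisfying \eqref{global}. It is therefore consistent in $T$. By the last assertion of Lemma \ref{LEM:local}, it depends only on $(\fg,\fm)$. Time reversal defines it for $t<0$.

Let $X_N\to X$ as in (i). Then $X$ has law $\rho$, and
\[
\|\Phi^N(X_N)-\Phi(X)\|_T\le\|(\Phi^N-\Psi^\eta)(X_N)\|_T+\|\Psi^\eta(X_N)-\Psi^\eta(X)\|_T+\|(\Psi^\eta-\Phi)(X)\|_T .
\]
Letting $N\to\infty$ and then $\eta\to0$ proves (i).

Finally, $\Phi_0=\mathrm{id}$ by construction. The variables $\Phi^N_{t'}(X_N)$ have law $\rho_N$ and converge in probability to $\Phi_{t'}(X)$, which therefore has law $\rho$. Applying (i) to this sequence gives $\Phi_{t+t'}(X)=\Phi_t(\Phi_{t'}(X))$ almost surely. This proves (ii).
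\end{proof}

\end{document}
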